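\documentclass[12pt]{amsart}
\usepackage{amssymb}
\usepackage{enumitem}
\usepackage[margin=1in]{geometry}
\usepackage[colorlinks=true,allcolors=blue]{hyperref}

\newcommand{\RR}{\mathbb R}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\FF}{\mathbb F}
\newcommand{\HH}{\mathbb H}
\newcommand{\HF}{\mathit{HF}}
\newcommand{\HFa}{\widehat{\mathit{HF}}}
\newcommand{\HFLa}{\widehat{\mathit{HFL}}}
\newcommand{\HFred}{\mathit{HF}_{\mathrm{red}}}
\newcommand{\SFH}{\mathit{SFH}}
\newcommand{\SpinC}{\mathrm{spin}^c}
\newcommand{\spinc}{\mathfrak s}
\newcommand{\bdy}{\partial}
\newcommand{\wt}{\widetilde}
\newcommand{\OO}{\mathcal O}
\newcommand{\LL}{\mathcal L}
\newcommand{\Hor}{\mathsf H}
\newcommand{\Ver}{\mathsf V}
\DeclareMathOperator{\vol}{vol}

\numberwithin{equation}{section}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem{lemma}[equation]{Lemma}
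\newtheorem{corollary}[equation]{Corollary}
\newtheorem{definition}[equation]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[equation]{Remark}

\begin{document}
\title{Exponential growth of Heegaard Floer homology in finite covers}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $Y$ be a closed, irreducible $3$-manifold with a hyperbolic piece. We find a finite cover $Y_0$ of $Y$ such that every $d$-fold cover $Z$ of $Y_0$, regular or not, satisfies
\[
\dim\HFa(Z;\FF_2)\geq (4/3)^d.
\]
For aspherical manifolds with no hyperbolic piece the growth in deep covers is subexponential. Thus the ranks of the Floer homology groups of finite covers detect the presence of hyperbolic geometry. A sutured version gives exponential growth of link Floer homology in branched covers of hyperbolic links.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

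The dimension of the Heegaard Floer group $\HFa(Y)$ \cite{OS} is a measure of the complexity of a closed, oriented $3$-manifold $Y$. It is defined by counting holomorphic disks, and its relationship with the fundamental group and the geometry of $Y$ remains obscure. One way to probe that relationship is to pass to finite covers. The main result of this paper is that a hyperbolic piece forces exponential growth in all sufficiently deep covers.

\begin{theorem}\label{thm:main}
Let $Y$ be a closed, oriented, irreducible $3$-manifold whose geometric decomposition has a hyperbolic piece. There is a finite cover $Y_0$ of $Y$, containing a closed oriented surface $S$ and a theta graph $\Theta$, such that for every finite cover $\pi\colon Z\to Y_0$,
\[
\dim \HF^+\bigl(Z\,|\,\pi^{-1}(S)\bigr)=\#\bigl\{\text{perfect matchings of }\pi^{-1}(\Theta)\bigr\}.
\]
Moreover, if $\pi$ has degree $d$ then
\[
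\dim\HFa(Z)\geq (4/3)^d\qquad\text{and}\qquad \dim\HFred(Z)\geq (4/3)^d .
\]
\end{theorem}

Here $\HF^+(Z|R)$ is the sum of the groups $\HF^+(Z,\spinc)$ with $\langle c_1(\spinc),[R]\rangle=-\chi(R)$, and a theta graph consists of two vertices joined by three edges. Coefficients are always in $\FF_2$. Covers are connected, but surfaces and sutured manifolds need not be.

The known rank inequalities for covers come mostly from Smith theory. They include those of Hendricks \cite{Hendricks}, Lipshitz--Treumann \cite{LT} and Large \cite{Large} for double covers of various kinds, of Lidman--Manolescu \cite{LM} for regular covers of prime power degree between rational homology spheres, and of Hendricks--Lidman--Lipshitz \cite{HLL} for double covers branched along nullhomologous links. Bao--Lawson--Mak \cite{BLM} recently extended localization in Lagrangian Floer theory to odd primes. Such arguments require a $p$-group of deck transformations, and their conclusion is that the rank does not drop. More is expected: Lidman--Manolescu asked about arbitrary covers, and Karakurt--Lidman \cite{KL} conjectured a rank inequality for all maps of nonzero degree between integer homology spheres. Theorem~\ref{thm:main} uses no symmetry of the cover.

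A second line of work concerns ordinary homology. Bergeron--Venkatesh \cite{BV}, L\"uck \cite{Luck} and L\^e \cite{Le} conjectured that the torsion in $H_1$ grows exponentially, at the rate $\vol(Y)/6\pi$, in suitable towers of covers. Liu \cite{LiuOdd} built an exhausting tower with exponential torsion growth over each closed hyperbolic $3$-manifold. On the other hand, Guo \cite{Guo} found exhausting towers over cusped hyperbolic manifolds with no torsion at all. Since $\HFa$ of a rational homology sphere has Euler characteristic $|H_1|$, Theorem~\ref{thm:main} can be viewed as a qualitative Floer-theoretic form of these conjectures, in which the covers beyond $Y_0$ are arbitrary.

The hypothesis of a hyperbolic piece cannot be dropped. Define the lower and upper growth rates
\[
\underline{g}(Y)=\sup_{Y_0}\ \inf_{Z\to Y_0}\frac{\log\dim\HFa(Z)}{\deg(Z\to Y)},\qquad
\overline{g}(Y)=\inf_{Y_0}\ \sup_{Z\to Y_0}\frac{\log\dim\HFa(Z)}{\deg(Z\to Y)},
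\]
where $Y_0$ runs over finite covers of $Y$ and $Z$ over finite covers of $Y_0$.

\begin{theorem}\label{thm:detect}
Let $Y$ be a closed, oriented, aspherical $3$-manifold. If $Y$ has a hyperbolic piece then $0<\underline g(Y)\leq\overline g(Y)<\infty$. Otherwise $\underline g(Y)=\overline g(Y)=0$.
\end{theorem}

So, along any tower which eventually factors through every finite cover of $Y$, the dimension of $\HFa$ grows exponentially in the degree exactly when $Y$ has positive simplicial volume. We also obtain a rank inequality for irregular covers, with a uniform threshold on the degree.

\begin{corollary}\label{cor:inequality}
Let $Y_0$ be as in Theorem~\ref{thm:main}. There is a $c>0$ such that for every finite cover $Z\to Y_0$ and every $k$-fold cover $Z'\to Z$,
\[
\dim\HFa(Z')\geq\bigl(\dim\HFa(Z)\bigr)^{ck}.
\]
In particular, $\dim\HFa(Z')\geq\dim\HFa(Z)$ whenever $k\geq 1/c$.
\end{corollary}

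The lower bound has a counterpart for manifolds with boundary.

\begin{proposition}\label{prop:sutured}
Let $X$ be a compact, oriented $3$-manifold with nonempty boundary whose interior is hyperbolic of finite volume. There is a finite cover $X_0$ of $X$ with the following property. If $X'\to X_0$ is a $d$-fold cover and $\gamma$ is any system of essential sutures meeting every component of $\bdy X'$, then
\[
\dim\SFH(X',\gamma)\geq(4/3)^d .
\]
\end{proposition}

If $X$ is the exterior of a link $L$, this bounds from below the link Floer homology $\HFLa$ of the preimage of $L$ in every branched cover whose unbranched part factors through $X_0$.

\begin{remark}
The degree of $Y_0\to Y$ comes from subgroup separability, and the proof gives no control of it. In particular, we do not show that $\underline g(Y)$ is at least a universal multiple of the volume. Nor do we say anything about covers which do not factor through $Y_0$, or about general maps of nonzero degree.
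\end{remark}

Here is the idea of the proof. After passing to a cover, $Y$ fibers over the circle, and the suspension flow contains a Smale horseshoe. In a further cover we construct a surface $S$, transverse to the flow, whose complement consists of a genus two handlebody $N$ around the horseshoe together with a product region. This picture lifts to any cover $Z$. By excision, the Floer homology of $Z$ in the top grading is the sutured Floer homology of the preimage $\wt N$ of $N$. The latter is graded by $H_1(\wt N)$, whose rank is linear in the degree however small $H_1(Z)$ may be, and this grading separates all of the generators.

Section~\ref{sec:background} collects the results we use about pseudo-Anosov maps, $3$-manifold groups and excision. The surface $S$ is constructed in Section~\ref{sec:horseshoe}, which contains most of the work and involves no Floer theory. Theorem~\ref{thm:main} is proved in Section~\ref{sec:proof}, and the remaining statements in Section~\ref{sec:applications}.

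\section{Background}\label{sec:background}

\subsection{Pseudo-Anosov maps}\label{sec:pA}
Let $X$ be the mapping torus of a pseudo-Anosov homeomorphism of a compact surface $F$, with dilatation $\lambda$; see \cite{FLP}. Let $\Gamma=\pi_1(X)$, let $\phi\colon\Gamma\to\ZZ$ be the class of the fibration, and let $\OO$ be the universal cover of $F$. Then $\wt X=\OO\times\RR$, the deck transformations have the form
\[
g(p,t)=(gp,\,t+\phi(g)),
\]
and the orbits of the suspension flow are the lines $\{p\}\times\RR$. The invariant measured foliations lift to $\OO$. We call them horizontal and vertical, in such a way that $g$ multiplies horizontal lengths by $\lambda^{\phi(g)}$ and vertical lengths by $\lambda^{-\phi(g)}$.

A leaf is \emph{regular} if it misses the singularities and $\bdy\OO$. A regular leaf is a properly embedded line. A horizontal (or vertical) \emph{band} is the closed region between two regular horizontal (or vertical) leaves. A \emph{rectangle} is a flat rectangle with horizontal and vertical sides and no singularities. A point of $\OO$ is \emph{periodic} if it is fixed by some $g$ with $\phi(g)>0$. We use the following standard facts.
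\begin{enumerate}[label=(A\arabic*)]
\item\label{A:cross} A horizontal and a vertical leaf meet at most once. If two regular horizontal leaves both cross two regular vertical leaves, the four leaves bound a rectangle. Rectangles of a given height have bounded width, and vice versa.
\item\label{A:distance} If $p$ lies outside a horizontal band, then the vertical lengths of paths from $p$ to the band are bounded away from zero. The same holds with the two directions exchanged.
\item\label{A:periodic} Nonsingular interior periodic points are dense. The leaves through such a point are regular and contain no other periodic point. An element fixing such a point, with $\phi\neq0$, is not peripheral and fixes no other point.
\end{enumerate}

\subsection{Surface subgroups and separability}
We need four results about $3$-manifold groups. Let $Y$ be as in Theorem~\ref{thm:main}, and let $X$ be a compact oriented $3$-manifold with interior $\HH^3/\Gamma$ of finite volume.
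\begin{enumerate}[label=(G\arabic*)]
\item\label{G:fiber} Both $Y$ and $X$ have finite covers which fiber over the circle \cite{Agol,Wise,PW}.
\item\label{G:surface} Any two distinct points of $\bdy\HH^3$ are separated by the limit circle of a closed quasi-Fuchsian surface subgroup of $\Gamma$ \cite{KahnMarkovic,CooperFuter}.
\item\label{G:LERF} Every finitely generated subgroup of $\Gamma$ is an intersection of finite-index subgroups \cite{Agol,Wise}.
\item\label{G:efficient} If $X$ is a JSJ piece of $Y$, then every finite-index subgroup of $\Gamma$ is the intersection of $\Gamma$ with a finite-index subgroup of $\pi_1(Y)$ \cite[Theorem A]{WZ}.
\end{enumerate}

\subsection{Excision}
\begin{definition}
A \emph{cut pair} $(Z,R)$ consists of a closed, oriented, possibly disconnected $3$-manifold $Z$ and a closed oriented surface $R\subset Z$ meeting every component of $Z$, such that
\begin{itemize}
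\item every component of $R$ has genus at least two, and
\item on each component of $Z$ cut along $R$, the incoming boundary $R_-$ and the outgoing boundary $R_+$ have the same Euler characteristic.
\end{itemize}
Let $h(Z,R)$ be the product of $\dim\HF^+(Z_i|R\cap Z_i)$ over the components $Z_i$ of $Z$.
\end{definition}

By the adjunction inequality, the $\SpinC$-structures which contribute to $h(Z,R)$ are extremal on each component of $R$. The numbers $-\chi(R_j)$ form a positive circulation on the directed graph dual to $R$. So no component of $R$ separates, and two components which together separate a component of $Z$ are homologous.

Given disjoint oriented surfaces $\Sigma_1,\Sigma_2$ and an orientation-preserving homeomorphism between them, to \emph{cross-glue} means to cut along both and attach the negative side of each to the positive side of the other. We use the same word for curves in a surface.

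A \emph{closure} of a balanced sutured manifold $(N,\gamma)$ is a cut pair with $R$ connected, obtained by attaching $P\times[0,1]$ to $N$ along the sutures, for a connected surface $P$ of positive genus, and then gluing the two boundary components together.

\begin{theorem}[Kronheimer--Mrowka, Lekili]\label{thm:excision}
Let $(Z,R)$ be a cut pair.
\begin{enumerate}[label=(E\arabic*)]
\item\label{E:surface} Cross-gluing along two components of $R$ of the same genus preserves $h$.
\item\label{E:torus} Let $T_1,T_2$ be disjoint tori which meet $R$ transversely in parallel, coherently oriented, essential circles, and suppose some $1$-cycle in $R$ meets each $T_i$ once, positively. If cross-gluing along $T_1,T_2$, matching up these circles, gives a cut pair, then it preserves $h$.
\item\label{E:closure} If $(Z,R)$ is a closure of $(N,\gamma)$, then $h(Z,R)=\dim\SFH(N,\gamma)$.
\item\label{E:U} If $Z$ is connected, then $U$ acts by zero on $\HF^+(Z|R)$.
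\end{enumerate}
\end{theorem}

\begin{proof}
We identify Heegaard and monopole Floer homology by \cite{KLT}. Statements \ref{E:surface} and \ref{E:torus} are the excision theorems \cite[Theorems 3.1 and 3.2]{KM}, in the form used in \cite[Section 4]{KM}: the excision cobordism respects the evaluation of $c_1$ on $R$, and the local coefficients needed for tori can be removed because the $1$-cycle lies in $R$ \cite[Corollary 3.4]{KM}. Excision is stated there for nonseparating surfaces which either lie in different components or are homologically independent. The only other possibility here is that the two surfaces are homologous, and then cross-gluing is the inverse of the operation in the first case. Statement \ref{E:closure} is due to Lekili \cite{Lekili}; see also \cite{BaldwinSivek}.

For \ref{E:U}, cross-glue a component $R_1$ of $R$ with a fiber of $R_1\times S^1$. The result is $Z$ again. The excision isomorphism is induced by a connected cobordism, so it identifies the action of $U$ with the action on the factor $\HF^+(R_1\times S^1|R_1)\cong\FF_2$, which is zero.
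\end{proof}

\section{Isolating a horseshoe}\label{sec:horseshoe}

In this section $Y$ is either a manifold as in Theorem~\ref{thm:main} or a compact manifold as in Proposition~\ref{prop:sutured}. By \ref{G:fiber} and the Nielsen--Thurston classification, after replacing $Y$ by a finite cover we may assume that $Y$ is the mapping torus of a homeomorphism which is pseudo-Anosov on an invariant subsurface $F$, and that the mapping torus $X$ of $F$ is a geometric piece of $Y$. (Possibly $X=Y$.) We keep the notation of Section~\ref{sec:pA}. We work with continuous flows and locally flat surfaces, which is harmless in dimension three. Our goal is the following.

\begin{proposition}\label{prop:isolate}
There are a finite cover $Y_0\to Y$ and a properly embedded surface $S\subset Y_0$, transverse to the suspension flow, such that $Y_0$ cut along $S$ has the form
\[
N\cup_{\gamma\times[0,1]}\bigl(P\times[0,1]\bigr).
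\]
Here $P$ is a compact surface, the intervals $\{p\}\times[0,1]$ are flow lines, and $(N,\gamma)$ is a sutured genus two handlebody, disjoint from $\bdy Y_0$, with these properties:
\begin{enumerate}[label=(N\arabic*)]
\item\label{N:handles} $N$ is obtained from $R_-(\gamma)\times[0,1]$ by attaching a $1$-handle and a $2$-handle which runs over it three times. The three gradient trajectories joining the corresponding critical points form a theta graph $\Theta$ which is a spine of $N$.
\item\label{N:sutures} The surfaces $R_\pm(\gamma)$ are pairs of pants, and $\phi$ is nonzero on each suture.
\end{enumerate}
\end{proposition}

The handlebody $N$ is a thickened Lorenz template \cite{BirmanWilliams}, and an isolating block in the sense of Conley \cite{Conley}. The principle that a cohomology class which is nonnegative on orbits should be dual to a transverse surface goes back to Fried \cite{Fried} and Mosher \cite{Mosher}. Finite covers were used to expose subsystems of a suspension flow on faces of its cone of homology directions by Liu \cite{LiuRadius}. What we need is to expose one prescribed horseshoe and nothing else, and we do this directly.

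\subsection{The horseshoe}\label{sec:block}
Choose a rectangle $D=I\times J$ in the interior of $\OO$ with sides on regular leaves. Then $D=\Hor\cap\Ver$ for a horizontal band $\Hor$ and a vertical band $\Ver$. By \ref{A:periodic} there are elements $a,a'\in\Gamma$ with $\phi>0$ which fix distinct points in the interior of $D$. They are loxodromic and have no common power, so their fixed point sets in $\bdy\HH^3$ are disjoint. By \ref{G:surface}, choose a closed quasi-Fuchsian surface subgroup $A<\Gamma$ whose limit circle separates the attracting and repelling points $a^+$ and $a^-$. We may assume that $A$ preserves each side of this circle.

Put $b=a^k(a')^ka^k$, with $k$ large. Then $b^\pm$ is close to $a^\pm$, so the limit circle separates $\{a^+,b^+\}$ from $\{a^-,b^-\}$. Each of $a$ and $a'$ contracts the interval of horizontal leaves meeting $D$ into its interior, and its inverse does the same to the vertical leaves. Hence so does $b$, and $b$ fixes an interior point of $D$. This point is not the fixed point of $a$, since $(a')^k$ does not fix the latter. In particular, the four points $a^\pm,b^\pm$ are distinct.

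For a large even integer $m$, set
\[
x=a^{m\phi(b)},\qquad y=b^{m\phi(a)},\qquad H=\langle x,y\rangle,\qquad n=\phi(x)=\phi(y).
\]
Call $x,y$ the \emph{positive letters} and $x^{-1},y^{-1}$ the \emph{negative letters}. Write $p_s\in D$ for the fixed point of the positive letter $s$. By \ref{A:periodic}, after reflecting the coordinates on $D$ we may assume that $p_x$ lies below and to the left of $p_y$. We impose two conditions on $m$, one in $\HH^3$ and one in $\OO$.

Let $\Pi\subset\HH^3$ be the preimage of a closed collar of an incompressible closed surface in $\HH^3/A$. Thus $\Pi$ is a thickened plane on which $A$ acts cocompactly, and it separates $a^+,b^+$ from $a^-,b^-$. Identify $\wt X$ with $\HH^3$ if $X$ is closed, and otherwise with the complement of a $\Gamma$-invariant family of open horoballs whose closures miss $\Pi$. Choose closed half-spaces $E_x,E_{x^{-1}},E_y,E_{y^{-1}}$ about $a^+,a^-,b^+,b^-$, whose closures in $\HH^3\cup\bdy\HH^3$ are disjoint from each other and from that of $\Pi$. Let $E$ be their union. For $m$ large, $r(\HH^3\setminus E_{r^{-1}})\subset E_r$ for each letter $r$. So $H$ is free on $x$ and $y$, and
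\begin{equation}\label{eq:schottky}
g(\HH^3\setminus E)\subset E_r\quad\text{if the reduced word $g$ begins with $r$.}
\end{equation}

In $\OO$, choose disjoint horizontal bands $W_x,W_y$ in the interior of $\Hor$, and disjoint vertical bands $W_{x^{-1}},W_{y^{-1}}$ in the interior of $\Ver$. We take them to be bounded by leaves which meet $D$, with $p_s$ in the interior of $W_s\cap W_{s^{-1}}$. For distinct letters $r,r'$,
\begin{equation}\label{eq:bands}
W_r\cap W_{r'}=\varnothing\ \text{ if $r,r'$ have the same sign},\qquad W_r\cap W_{r'}\subset D\ \text{ otherwise}.
\end{equation}

\begin{lemma}\label{lem:pingpong}
For $m$ large, $s\Hor\subset W_s$ and $s^{-1}\Ver\subset W_{s^{-1}}$ for each positive letter $s$, and $rW_{r'}\subset W_r$ for all letters with $r'\neq r^{-1}$. Consequently $gD\subset W_r$ if the reduced word $g$ begins with $r$.
\end{lemma}

\begin{proof}
The first two inclusions hold because $s$ contracts the vertical leaf through $p_s$ and expands the horizontal one. They give $rW_{r'}\subset W_r$ when $r$ and $r'$ have the same sign. By symmetry, it remains to show that $xW_{y^{-1}}\subset W_x$.

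Let $L$ be the boundary leaf of $W_{y^{-1}}$ which faces $p_x$. The leaf $xL$ crosses the horizontal leaf through $p_x$ at a distance which tends to infinity with $m$. By \ref{A:cross}, for $m$ large it misses both boundary leaves of $W_x$. Those two leaves cross the vertical leaf through $p_x$, so they lie on the same side of $xL$ as $p_x$. The other side of $xL$ is therefore contained in $W_x$, and its closure contains $xW_{y^{-1}}$.
\end{proof}

Fix $m$ from now on. Direct the edges of the Cayley tree of $H$ from $g$ to $gs$, for $s$ a positive letter.

\begin{lemma}\label{lem:itinerary}
Let $p\in\OO$.
\begin{enumerate}
\item The set $\{g\in H\mid p\in gD\}$ is either empty or the vertex set of a directed path.
\item If the orbit $\{p\}\times\RR$ has relatively compact image in $\wt X/H$, then this set is a bi-infinite path.
\end{enumerate}
\end{lemma}

\begin{proof}
Suppose that $p\in g_1D\cap g_2D$, and let $g$ be an interior vertex of the geodesic from $g_1$ to $g_2$. Let $r\neq r'$ be the first letters of $g^{-1}g_1$ and $g^{-1}g_2$. Then $g^{-1}p\in W_r\cap W_{r'}$. By \eqref{eq:bands}, the letters have opposite signs and $p\in gD$. This proves (1).

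For (2), choose a compact set $\mathcal K\subset\wt X$ and elements $g_j\in H$ with $(p,j)\in g_j\mathcal K$ for all $j\in\ZZ$. The elements $g_j^{-1}g_{j+1}$ lie in a finite set and $\phi(g_j)-j$ is bounded. So $(g_j)$ is a quasigeodesic in the Cayley tree, and stays near a geodesic line. We claim that $p\in gD$ for every vertex $g$ of this line. Translating, assume that $g=1$, and let $r\neq r'$ be the first letters of the forward and backward rays.

Since $\phi$ tends to $+\infty$ along the forward ray, that ray has an initial word $us$ with $s$ a positive letter. For large $j$, the rectangle $g_jD$ lies in the horizontal band $uW_s\subset W_r$. The points $g_j^{-1}p$ lie in a compact set, so $p$ is joined to $g_jD$ by a path of vertical length $O(\lambda^{-j})$. By \ref{A:distance}, $p\in uW_s\subset W_r$. Symmetrically $p\in W_{r'}$, and \eqref{eq:bands} gives $p\in D$.
\end{proof}

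We can now build $N$. For a positive letter $s$, write $D\cap s^{-1}D=I_s\times J$ and $D\cap sD=I\times J_s$. The element $s$ maps the first rectangle onto the second, preserving the direction of each coordinate because $m$ is even. Choose piecewise linear functions $\alpha\colon I\to[-n/2,n/2]$ and $\beta\colon J\to[-n/2,n/2]$ as follows. The function $\alpha$ equals $n/2$ on $\bdy I$, equals $-n/2$ on $I_x\cup I_y$, equals $-n/4$ at the midpoint of the gap between $I_x$ and $I_y$, and is linear in between. The function $-\beta$ is defined in the same way from $J,J_x,J_y$. Set
\[
B=\{(u,v,t)\in I\times J\times\RR\mid \alpha(u)\leq t\leq\beta(v)\},\qquad
\wt N=\bigcup_{g\in H}gB,\qquad N=\wt N/H .
\]
The set $B$ is a ball shaped like the letter X. As $t$ increases, the two legs $I_s\times J$ merge, and then split into the two arms $I\times J_s$. By Lemma~\ref{lem:itinerary}, $N$ is obtained from $B$ by gluing the top of each arm to the bottom of the corresponding leg.

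If $p\in D\cap sD$, then $\{p\}\times\RR$ meets $B$ in an interval ending at height $n/2$ and meets $sB$ in an interval starting there. So Lemma~\ref{lem:itinerary} has the following consequences.
\begin{enumerate}[label=(B\arabic*)]
\item\label{B:interval} Every orbit in $\wt X$ meets $\wt N$ in a connected set.
\item\label{B:trapped} For each compact subset of $\wt X/H$, there is a bound on the duration of orbit segments in that subset whose interiors miss $N$.
\end{enumerate}
To see \ref{B:trapped}, note first that $\bdy N$ is the union of the surface $N_-$ along which orbits enter $N$ and the surface $N_+$ along which they leave. These are the images of
\[
B\cap\{t=\alpha(u),\ u\notin\operatorname{int}(I_x\cup I_y)\}\quad\text{and}\quad
B\cap\{t=\beta(v),\ v\notin\operatorname{int}(J_x\cup J_y)\}.
\]
If \ref{B:trapped} failed, a limit of longer and longer segments would be a relatively compact orbit missing the interior of $N$. But by Lemma~\ref{lem:itinerary}(2) such an orbit lies in $N$ for all time, so it lies in the interior.

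Let $\gamma=N_-\cap N_+$, so that $R_\pm(\gamma)=N_\pm$.

\begin{lemma}\label{lem:N}
The sutured manifold $(N,\gamma)$ satisfies \ref{N:handles} and \ref{N:sutures}.
\end{lemma}

\begin{proof}
The upper half $B\cap\{t\geq0\}$ is the product of a disk with an interval in the $u$-direction, and it meets $N_-$ in the two end disks. So it is a $1$-handle attached to $N_-$. Symmetrically, the lower half is a $1$-handle attached to $N_+$, that is, a $2$-handle. In $N$ the two halves meet in three rectangles, one at height $0$ and two at height $n/2$, and each runs once along the $1$-handle. This gives \ref{N:handles}.

The sutures meet $B$ in eight arcs. Four run from bottom to top along the outer corners, two join inner corners of the legs, and two join inner corners of the arms. The lower left outer arc closes up to a curve representing $x$, and the upper right one closes up to a curve representing $y$. The other six arcs form a single curve, which crosses the top of each arm twice upward and once downward. So the sutures represent $[x]$, $[y]$ and $[x]+[y]$ in $H_1(N)$, up to sign, and $\phi$ takes the values $n$, $n$ and $2n$ on them. No one or two of these curves bound, so $N_\pm$ are connected. Since $\chi(N_\pm)=-1$, they are pairs of pants.
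\end{proof}

\subsection{The cover}
The class dual to $S$ will be $\phi-n\psi$, where $\psi$ is dual to a closed surface covered by $\Pi$. Orbits in the horseshoe cross this surface once every $n$ units of time. We choose a cover in which orbits away from the horseshoe cross it at most half as often. Fix $o\in\Pi$, and let $d(\cdot,\cdot)$ denote hyperbolic distance.

\begin{lemma}\label{lem:cover}
For every $\rho>0$ there are a finite-index subgroup $Q<A$ and a finite-index subgroup $\Gamma_0<\Gamma$ containing $H$ and $Q$ such that, for $g\in\Gamma_0$,
\begin{enumerate}
\item if $d(Ho,gHo)\leq\rho$ then $g\in H$;
\item if $d(Ho,g\Pi)\leq\rho$ then $g\in HQ$;
\item if $d(\Pi,g\Pi)\leq\rho$ then $g\in QHQ$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $E^*=E\cup\{o\}$, which contains $Ho$. The closure of the $\rho$-neighborhood of $E^*$ in $\HH^3\cup\bdy\HH^3$ misses the limit set of $A$. So only finitely many $q\in A$ satisfy $d(E^*,qE^*)\leq\rho$. Choose $Q$ to contain none of these except the identity.

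Suppose first that $g$ lies in $K=\langle H,Q\rangle$. Write $g=h_0q_1h_1\cdots q_lh_l$, with $h_i\in H$, $q_i\in Q$, and all factors nontrivial except perhaps $h_0$ and $h_l$. Nontrivial elements of $Q$ send $E^*$ into $\HH^3\setminus E$, and nontrivial elements of $H$ send $\HH^3\setminus E$ into $E$. So if $l\geq1$ then $h_0^{-1}gHo\subset q_1E^*$, and if also $h_l\neq1$ then $h_0^{-1}g\Pi\subset q_1E^*$. Since $d(E^*,q_1E^*)>\rho$, this proves (1). For (2), multiply $g\notin HQ$ on the right by an element of $Q$ to arrange that $l\geq 1$ and $h_l\neq1$. For (3), multiply $g\notin QHQ$ on both sides to arrange also that $h_0\neq1$, and use $h_0^{-1}\Pi\subset E$.

The groups $H$ and $Q$ act cocompactly on $Ho$ and $\Pi$. So the elements of $\Gamma$ satisfying one of the three inequalities lie in finitely many double cosets $KgK$. By \ref{G:LERF}, some finite-index subgroup $\Gamma_0\supset K$ misses all of these double cosets other than $K$.
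\end{proof}

For $\rho$ to be chosen below, \ref{G:efficient} gives a finite cover $Y_0\to Y$ containing $X_0=\wt X/\Gamma_0$ as a flow-invariant piece. When $\rho$ is large, (1) shows that $N$ embeds in $X_0$.

For an orbit segment $\ell$, write $|\ell|$ for its duration. For a continuous function $f$ with values in $\RR$ or $\RR/\ZZ$, write $f(\ell)\in\RR$ for the total change in $f$ along $\ell$.

\begin{lemma}\label{lem:estimate}
If $\rho$ is large, there are constants $c,C>0$ and a continuous function $f\colon Y_0\to\RR/\ZZ$, vanishing on $N$, with the following property. Every orbit segment $\ell$ whose interior misses $N$ satisfies $f(\ell)\geq c|\ell|-C$. If both endpoints of $\ell$ lie in $N$, then $f(\ell)\geq c|\ell|$.
\end{lemma}

\begin{proof}
We begin with some choices which do not depend on $\rho$. Let $\epsilon\colon\HH^3\to[0,1]$ be a continuous, $A$-invariant function which equals $1$ on the side of $\Pi$ containing $E_x\cup E_y$ and $0$ on the other side. For $q=(p,t)\in\wt X$, define
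\[
f_H(q)=t-n\sum_{h\in H}\bigl(\epsilon(hq)-\epsilon(ho)\bigr).
\]
The sum is locally finite. For a positive letter $s$, \eqref{eq:schottky} shows that $\epsilon(hso)=\epsilon(ho)$ unless $h\in\{1,s^{-1}\}$. Therefore
\[
f_H(sq)-f_H(q)=n-n\bigl(\epsilon(so)-\epsilon(s^{-1}o)\bigr)=0,
\]
so $f_H$ descends to a real-valued function on $\wt X/H$.

Let $\kappa$ bound the diameters of orbit segments of duration at most one in $\wt X$. Let $U_r\subset\wt X/H$ be the image of the closed $r$-neighborhood of $Ho$ in $\wt X$. The points within $2n\kappa$ of both $\Pi$ and $E$ form a compact set. So we can choose $U=U_{r_0}$ to contain $N$, as well as the image of every point of $\wt X$ within $2n\kappa$ of two different translates $h\Pi$, $h\in H$. Put
\[
\Omega=\max_Uf_H-\min_Uf_H,\qquad T_0=4(n+3\Omega).
\]
Now choose $\rho>\max(2n\kappa,3r_0)$ so large that an orbit needs time at least $T_0$ to travel between $U$ and the complement of $U'=U_{\rho/3}$. By Lemma~\ref{lem:cover}(1), we may regard $U'$ as a subset of $X_0$.

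By Lemma~\ref{lem:cover}(3), the translates $g\Pi$, for $g\in\Gamma_0/Q$, are disjoint. So $\Pi/Q$ embeds in $X_0$, and $\epsilon$ induces a map $\sigma\colon Y_0\to\RR/\ZZ$ which vanishes outside $\Pi/Q$. Let $\theta\colon Y_0\to\RR/\ZZ$ be the pullback of the fibration of $Y$, and set $f_0=\theta-n\sigma$. We have two estimates.
\begin{itemize}
\item If $\ell\subset U'$, then $f_0(\ell)=f_H(\ell)$. This follows from Lemma~\ref{lem:cover}(2).
\item If the interior of $\ell$ misses $U$, then $f_0(\ell)\geq|\ell|/2-n$. Indeed, divide $\ell$ into $\lceil|\ell|/2n\rceil$ pieces of duration at most $2n$. By Lemma~\ref{lem:cover}(3) and the choice of $U$, a lift of each piece meets at most one $\Gamma_0$-translate of $\Pi$, so $\sigma$ changes by at most one along it.
\end{itemize}

Let $\ell$ be a segment of positive duration whose interior misses $N$. If $\ell$ misses $U$, the second estimate applies. Otherwise, call a component of $\ell\setminus U$ an \emph{excursion} if it is not contained in $U'$. Suppose there are $k$ excursions, of total duration $\tau\geq kT_0$. The rest of $\ell$ consists of at most $k+1$ segments in $U'$. By \ref{B:trapped}, each of these has duration at most some constant $T_1$. Hence
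\begin{equation}\label{eq:duration}
|\ell|\leq\tau+(k+1)T_1 .
\end{equation}
All endpoints of these segments lie in $U$, except perhaps the endpoints of $\ell$. So the two estimates give
\begin{equation}\label{eq:gain}
f_0(\ell)\geq\frac{\tau}{2}-kn-(k+1)\Omega-C'\geq\frac{\tau}{4}+(2k-1)\Omega-C',
\end{equation}
where $C'$ is twice the oscillation of $f_H$ on $U'$. If both endpoints of $\ell$ lie in $U$, the term $C'$ can be omitted.

On $N$, the map $f_0$ has a real-valued lift which differs from $f_H$ by a constant. Extend this lift to a continuous function $Y_0\to\RR$, and subtract it from $f_0$ to obtain $f$. Put $c=1/(4+8T_1/T_0)$. The first assertion follows from \eqref{eq:duration} and \eqref{eq:gain}. If both endpoints of $\ell$ lie in $N$, then \ref{B:interval} shows that $\ell\not\subset U'$, so $k\geq1$. Then $f(\ell)\geq f_0(\ell)-\Omega\geq\tau/4\geq c|\ell|$.
\end{proof}

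\subsection{The transverse surface}
Next we correct $f$ to make it monotone along the flow. The correction is a variant of Ma\~n\'e's action potential \cite{Mane}.

\begin{lemma}\label{lem:lyapunov}
There is a continuous function $v\colon Y_0\to\RR$, vanishing on $N$, such that $f+v$ is strictly increasing along the flow outside $N$.
\end{lemma}

\begin{proof}
Choose a continuous function $w\colon Y_0\to[0,1]$ with zero set $N$, and put
\[
\LL(\ell)=f(\ell)-\frac c2\int_\ell w\,dt .
\]
By Lemma~\ref{lem:estimate}, $\LL(\ell)\geq c|\ell|/2-C$ if the interior of $\ell$ misses $N$, and $\LL(\ell)\geq0$ for every segment $\ell$ from $N$ to $N$.

Let $e_0(q)$ be the supremum of $0$ and the numbers $-\LL(\ell)$, where $\ell$ runs over orbit segments from $N$ to $q$. It is enough to consider segments whose interiors miss $N$, and hence segments of bounded duration. So $e_0$ is bounded and upper semicontinuous, and it vanishes on $N$. There is therefore a continuous function $e\geq e_0$ which vanishes on $N$.

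Let $\ell_{q,T}$ be the orbit segment of duration $T$ starting at $q$, and let $q_T$ be its other endpoint. Define
\[
v(q)=\inf_{T\geq0}\bigl(\LL(\ell_{q,T})+e(q_T)\bigr).
\]
Since $e\geq e_0$, we have $v=0$ on $N$. For the same reason, nothing is gained by continuing past the first time at which the orbit meets $N$. Up to that time, the expression is at least $cT/2-C$, which exceeds $\max e$ for large $T$. So the infimum may be taken over a fixed compact interval of times, and $v$ is continuous. Finally, $v(q)\leq\LL(\ell_{q,T})+v(q_T)$ by definition. This says that $(f+v)(\ell)\geq\frac c2\int_\ell w\,dt$ for every orbit segment $\ell$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:isolate}]
Let $S=(f+v)^{-1}(1/2)$. This set misses $N$. By Lemma~\ref{lem:lyapunov}, in a small flow box it is the graph of a continuous function over a piece of a fiber. So $S$ is a surface transverse to the flow, and we co-orient it by the flow. Let $M$ be $Y_0$ cut along $S$, with incoming boundary $S_-$ and outgoing boundary $S_+$.

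On $M$, the map $f+v$ lifts to a function with values in $[-1/2,1/2]$ which is zero on $N$. So an orbit in $M$ which leaves $N$ does not return to it. Since $v$ is bounded, Lemma~\ref{lem:estimate} shows that orbit segments in $M\setminus N$ have bounded duration. Thus $N_+$ flows forward homeomorphically onto a subsurface of $S_+$, and $N_-$ flows backward homeomorphically onto a subsurface of $S_-$. The union of the orbits in $M$ which meet $N$ is $N$ with collars attached to $N_\pm$, and we identify it with $N$. Let $P$ be the closure of the part of $S_-$ outside this union. Every orbit starting in $P$ runs to $S_+$, and the arrival time is continuous by transversality. So the rest of $M$ is $P\times[0,1]$, attached along $\gamma\times[0,1]$. Lemma~\ref{lem:N} completes the proof.
\end{proof}

\section{Proof of the main theorem}\label{sec:proof}

In a cover, the preimages of $S$ and $P$ may have many components, and those of $P$ may be planar. So the cover is not a closure in the usual sense. We first show that this makes no difference.

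\begin{proposition}\label{prop:closure}
Let $(Z,R)$ be a cut pair. Suppose that $Z$ cut along $R$ is
\[
M=N\cup_{\gamma\times[0,1]}\bigl(P\times[0,1]\bigr),
\]
where $(N,\gamma)$ is any nonempty balanced sutured manifold and $P$ is a compact surface. If each suture is nonseparating in the outgoing boundary $R_+$ of $M$, then $h(Z,R)=\dim\SFH(N,\gamma)$.
\end{proposition}

\begin{proof}
Take the disjoint union of $Z$ with its mirror image, in which the co-orientation of $R$ is reversed. By duality, the mirror image has the same value of $h$. Cross-glue each component of $R$ with its mirror image. The result is the double
\[
Z_P=DN\cup(P\times S^1)
\]
of $M$, with the surface $R_P=R_+\sqcup R_-$. Here $DN$ is the double of $N$ along $R_\pm(\gamma)$. By \ref{E:surface},
\[
h(Z_P,R_P)=h(Z,R)^2 .
\]

There are two ways to change $P$ without changing $h(Z_P,R_P)$. We may add a closed component of genus two. Also, by \ref{E:torus} applied to the tori $c_i\times S^1$, we may cross-glue $P$ along disjoint curves $c_1,c_2$, provided that some $1$-cycle in $R_+$ meets each $c_i$ once positively and that all components of the new $R_P$ have genus at least two.

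For each suture, add a closed genus two component, and cross-glue a nonseparating curve in it with a curve in $P$ parallel to the suture. This is allowed because the suture is nonseparating in $R_+$, and its effect is to add a handle to $P$. Now every component of $P$ has positive genus. Cross-gluing along nonseparating curves in different components, we can make $P$ connected.

At this point $R_+$ and $R_-$ are connected and have the same genus. Cross-gluing along them splits $Z_P$ into a closure of $(N,\gamma)$ and a closure of its mirror image. By \ref{E:surface} and \ref{E:closure}, $h(Z_P,R_P)=(\dim\SFH(N,\gamma))^2$.
\end{proof}

\begin{lemma}\label{lem:matchings}
Let $(N,\gamma)$ and $\Theta$ be as in Proposition~\ref{prop:isolate}. Let $(N',\gamma')$ be a disjoint union of covers of $(N,\gamma)$, of total degree $d$, and let $\Theta'$ be the preimage of $\Theta$. Then $\dim\SFH(N',\gamma')$ is the number of perfect matchings of $\Theta'$, and this number is at least $(4/3)^d$.
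\end{lemma}

\begin{proof}
Lift the handle decomposition in \ref{N:handles}. This gives a sutured Heegaard diagram whose $\alpha$- and $\beta$-circles correspond to the vertices of $\Theta'$, and whose intersection points correspond to the edges. The diagram is admissible because $H_2(N')=0$. Its generators are the perfect matchings of $\Theta'$.

Orient the edges by the gradient flow. The difference between the $\SpinC$-structures of two generators is Poincar\'e dual to the difference of the two matchings, viewed as a $1$-cycle in $N'$ \cite[Section 4]{Juhasz06}. For distinct matchings this is a nonzero cycle in the graph $\Theta'$, which is a spine of $N'$. So distinct generators lie in distinct $\SpinC$-structures, and the differential vanishes.

Finally, $\Theta'$ is a cubic bipartite multigraph with $2d$ vertices. Any such graph has at least $(4/3)^d$ perfect matchings, by Voorhoeve's theorem \cite{Voorhoeve}; see also \cite{Schrijver}.
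\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Take $Y_0$, $S$ and $\Theta$ from Proposition~\ref{prop:isolate}. Let $\pi\colon Z\to Y_0$ be a $d$-fold cover and let $R=\pi^{-1}(S)$. Then $Z$ cut along $R$ is $N'\cup(P'\times[0,1])$, where $N'$ and $P'$ are the preimages of $N$ and $P$. The class $\phi$ is nonzero on each suture of $N'$, so the sutures are nonseparating in $R_\pm$.

We check that $(Z,R)$ is a cut pair. The condition on Euler characteristics holds because $N'$ is balanced. By \ref{N:sutures}, a component of $R$ which contains a component of $R_\pm(\gamma')$ contains a subsurface with negative Euler characteristic and essential boundary. So it has genus at least two. Any other component of $R$ bounds a product on both sides. Since $Z$ is connected, it is parallel to a component of the first kind.

Proposition~\ref{prop:closure} and Lemma~\ref{lem:matchings} now give the formula for $\dim\HF^+(Z|R)$, and show that this number is at least $(4/3)^d$. The $\SpinC$-structures involved are not torsion, so $\HF^+(Z|R)$ is a summand of $\HFred(Z)$. By \ref{E:U} and the exact triangle relating $\HFa$ to the action of $U$ on $\HF^+$, we also have $\dim\HFa(Z)\geq2\dim\HF^+(Z|R)$.
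\end{proof}

\section{Applications}\label{sec:applications}

\subsection{Upper bounds}
Theorem~\ref{thm:detect} and Corollary~\ref{cor:inequality} need an upper bound on $\dim\HFa$. For a rational homology sphere one can simply count the generators of a Heegaard diagram. When $b_1>0$ the diagram may not be admissible, so we first reduce to handlebodies, in the spirit of \cite{BLY}. Triangulations are not required to be simplicial.

\begin{lemma}\label{lem:upper}
There is a universal constant $C$ such that $\dim\HFa(Z)\leq C^t$ for every closed, connected, oriented $3$-manifold $Z$ triangulated with $t$ tetrahedra.
\end{lemma}

\begin{proof}
Let $(W,\gamma)$ be a balanced sutured manifold and let $\beta\subset\bdy W$ be a simple closed curve meeting $\gamma$ twice. Attach a $2$-handle along $\beta$, with one arc of suture on each of its two faces, and call the result $W'$. Push $\beta$ into the interior of $W$, with the surface framing. In the $0$-surgery, $\beta$ bounds a product disk, and decomposing along this disk gives $W'$. This decomposition preserves $\SFH$ \cite[Lemma 9.13]{Juhasz06}. The $1$-surgery is $W$ with its sutures changed by a Dehn twist $\tau_\beta$. So, when $W'$ is balanced, the surgery exact triangle \cite{OS,GW} gives
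\begin{equation}\label{eq:handle}
\dim\SFH(W')\leq\dim\SFH(W,\gamma)+\dim\SFH(W,\tau_\beta\gamma).
\end{equation}

Remove a ball from each tetrahedron of $Z$, and put one suture on each resulting sphere. The sutured Floer homology of this manifold has dimension $2^{t-1}\dim\HFa(Z)$ \cite[Proposition 9.14]{Juhasz06}. The manifold is obtained from a regular neighborhood $V$ of the $1$-skeleton by attaching $2t$ two-handles, one for each triangle. Isotope the suture in each tetrahedron to cross each of the four adjacent handle faces once. Then every handle is attached as in the previous paragraph. By \eqref{eq:handle}, $\dim\HFa(Z)$ is at most a sum of $2^{2t}$ terms $\dim\SFH(V,\gamma')$. In each term, $\gamma'$ meets each tetrahedron in one of a universal finite list of patterns.

So $V$ has a triangulation with $O(t)$ simplices in which $R_\pm(\gamma')$ are subcomplexes. Take the associated handle decomposition relative to $R_-(\gamma')$, and cancel its $0$- and $3$-handles. This gives a sutured Heegaard diagram with $O(t)$ $\beta$-circles, each containing at most three intersection points. The diagram is admissible because $H_2(V)=0$, and it has $3^{O(t)}$ generators.
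\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:inequality}]
Triangulate $Y_0$ with $t$ tetrahedra, and let $d$ be the degree of $Z\to Y_0$. Then $\dim\HFa(Z)\leq C^{td}$ and $\dim\HFa(Z')\geq(4/3)^{kd}$. Take $c=\log(4/3)/(t\log C)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:detect}]
We have $\underline g(Y)\leq\overline g(Y)$ because any two finite covers have a common finite cover, and $\underline g(Y)\geq0$ because $\HFa$ never vanishes. The first assertion therefore follows from Theorem~\ref{thm:main} and Lemma~\ref{lem:upper}.

Suppose that $Y$ has no hyperbolic piece. By geometrization, after passing to a finite cover we may assume that $Y$ is a union of oriented circle bundles over compact oriented surfaces, glued along boundary tori \cite{AFW}. Since $Y$ is aspherical, the fibers have infinite order in $\pi_1(Y)$. Given $m\geq3$, residual finiteness provides a finite cover $Y_m$ in which every lift of every fiber has degree at least $m$. Let $Z$ be a finite cover of $Y_m$, of degree $d$ over $Y$. We give an economical description of $Z$; compare the rebuilding method of \cite{ABFG}. All implied constants depend only on $Y$.

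The manifold $Z$ is a union of circle bundles over surfaces $F_v$, glued along tori $T$. Let $k_T$ be the degree of $T$ over its image. Then
\[
\sum_v\bigl(1+|\chi(F_v)|+|\pi_0(\bdy F_v)|\bigr)=O(d/m),\qquad k_T\geq m,\qquad\sum_Tk_T=O(d).
\]
Trivialize those pieces of $Y$ which have boundary, so that each boundary torus has a basis consisting of a fiber $f$ and a section $c$. A boundary torus $T$ of the piece over $F_v$ then has a basis $m_vf$, $lc+jf$, where $lm_v=k_T$ and $0\leq j<m_v$. Relative to these bases, the Euler number of the piece is $\pm\sum j/m_v$, so its absolute value is at most $|\pi_0(\bdy F_v)|$. The gluing matrix along $T$ has entries $O(k_T)$. If instead $Y$ is a single closed circle bundle, then the Euler number of $Z$ is $O(d/m)$.

By the Euclidean algorithm, the gluing matrix along $T$ is, up to a factor from a fixed finite set, a product of $O(\log k_T)$ powers of the two standard Dehn twists, with exponents $a_i$ satisfying $\sum_i\log(1+|a_i|)=O(\log k_T)$. Put $L=d/m+\sum_T\log k_T$. If all of these exponents are replaced by numbers in $\{0,1\}$, the resulting manifold can be triangulated with $O(L)$ tetrahedra. So Lemma~\ref{lem:upper} bounds its Floer homology by $e^{O(L)}$.

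Now vary one exponent $a$, and let $r(a)$ be the dimension of $\HFa$ of the resulting manifold. The surgery exact triangle bounds $|r(a+1)-r(a)|$ by the dimension of $\HFa$ of the $0$-surgery on the twisting curve, and bounds that dimension by $r(0)+r(1)$. Hence $r(a)\leq(1+|a|)\bigl(r(0)+r(1)\bigr)$. Applying this to each exponent in turn gives
\[
\log\dim\HFa(Z)=O(L)=O\Bigl(d\,\frac{\log m}{m}\Bigr).
\]
Since $m$ was arbitrary, $\overline g(Y)=0$.
\end{proof}

\subsection{Manifolds with boundary}

\begin{proof}[Proof of Proposition~\ref{prop:sutured}]
Apply Proposition~\ref{prop:isolate} to $X$, obtaining $X_0$, $S$ and $N$. Let $X'\to X_0$ be a $d$-fold cover, and let $N'$ be the preimage of $N$. Write the preimage of $S$ as $R^\bdy\sqcup R^c$, where $R^c$ is the union of the closed components. Each torus of $\bdy X'$ is invariant under the flow, and $\bdy R^\bdy$ cuts it into product annuli. So $\bdy R^\bdy$ meets each torus in a nonempty family of parallel, coherently oriented, essential curves.

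Let $M_1$ be $X'$ cut along $R^\bdy$, with one suture on each of these annuli. Isotope $\gamma$ to meet $\bdy R^\bdy$ minimally. Decomposing $(X',\gamma)$ along $R^\bdy$ gives $M_1$, possibly with extra pairs of parallel sutures on the tori where $\gamma$ is parallel to $\bdy R^\bdy$. Surface decomposition does not increase the dimension of $\SFH$ \cite[Theorem 1.3]{Juhasz08}, and each extra pair of sutures doubles it \cite[Proposition 9.2]{Juhasz10}. Hence $\dim\SFH(X',\gamma)\geq\dim\SFH(M_1)$.

Let $(Z,\overline R)$ be a closure of $M_1$. Then $Z$ cut along $\overline R\sqcup R^c$ is the union of $N'$ and a product. If a suture of $N'$ separated a component of this surface, it would bound a subsurface missing the connected auxiliary surface of the closure. It would then be nullhomologous in $X'$, contrary to \ref{N:sutures}. As in the proof of Theorem~\ref{thm:main}, the components of $R^c$ have genus at least two. By the adjunction inequality, $\HF^+(Z|\overline R\sqcup R^c)$ is a summand of $\HF^+(Z|\overline R)$. So \ref{E:closure}, Proposition~\ref{prop:closure} and Lemma~\ref{lem:matchings} give
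\[
\dim\SFH(M_1)=h(Z,\overline R)\geq h(Z,\overline R\sqcup R^c)=\dim\SFH(N')\geq(4/3)^d.\qedhere
\]
\end{proof}

\end{document}
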